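# Boundary Rigidity and the Non-Abelian X-Ray Transform on Asymptotically Hyperbolic Manifolds of Dimension at Least Three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in dimension at least three, the renormalized distances between nearby points of an open subset of the conformal boundary determine a smooth asymptotically hyperbolic metric near that subset. As a consequence, an asymptotically hyperbolic manifold with a strictly convex function is determined up to isometry by its scattering map and, among simple metrics, by its renormalized boundary distance. This covers all simply connected ones of nonpositive curvature. The same method recovers complex connections and Higgs fields up to gauge. The main tool is a unique continuation theorem from infinity for X-ray transforms, which tolerates quadratic errors.

## 1. Introduction and Main Results

This paper concerns the recovery of an asymptotically hyperbolic manifold, together with a connection and a Higgs field on it, from measurements made at infinity along geodesics. Eptaminitakis and Grebnev [EGre] recover a unitary connection and a skew-Hermitian Higgs field on a known simple surface of this kind. We work in dimension three and higher, and the metric is one of the unknowns.

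The data are known to determine the Taylor series of the unknowns at infinity. That does not provide data on any hypersurface at finite distance, so the rigidity theorems for compact manifolds cannot be applied. We show that the data determine the unknowns on a whole collar of infinity. We begin with the geometric setting.

### 1.1 Setup

Let $M$ be a compact, connected, oriented manifold of dimension $n+1$ with connected boundary. A metric $g$ on the interior $M^\circ$ is **asymptotically hyperbolic (AH)** if, for a boundary defining function $\rho$, the metric $\rho^2g$ extends to a smooth metric on $M$ and $|d\rho|_{\rho^2g}=1$ on $\partial M$. A representative $h_0$ of the conformal class of $\rho^2g|_{T\partial M}$ singles out a defining function $\rho$ and a collar of $\partial M$ in which
$$g=\frac{d\rho^2+h_\rho}{\rho^2}.\tag{1.1}$$
Here $h_\rho$ is a smooth family of metrics on $\partial M$. We fix a representative for every metric we consider, and write $M_a$ for the complement of the collar $\{\rho<a\}$.

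Write covectors near $\partial M$ as $\xi\,d\rho/\rho+\eta\cdot dy$. By [GGSU, Section 2], the geodesic vector field divided by $\rho$ extends smoothly to $\rho=0$ in the variables $(\rho,y,\xi,\eta)$, and is transversal there. Thus, when a geodesic escapes to infinity, $(y,\eta)$ has a limit in $T^*\partial M$, and $y$ approaches its limit at the rate $O(\rho^2)$. Each point of $T^*\partial M$ is the incoming limit of exactly one geodesic.

The metric is **nontrapping** if every geodesic escapes in both directions. It is **simple** if, in addition, no nonzero Jacobi field tends to zero at both ends. On a simple AH manifold, two distinct boundary points are joined by exactly one geodesic [GGSU, Section 5]. A smooth function is **strictly convex** if its Hessian is positive definite.

### 1.2 The Boundary Data

The **renormalized length** of a geodesic $\gamma$ with two endpoints on $\partial M$ is
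$$L_g(\gamma)=\lim_{a\to0}\big(\operatorname{length}(\gamma\cap M_a)+2\log a\big).$$
For nontrapping $g$, the **scattering map** $S_g:T^*\partial M\to T^*\partial M$ sends the incoming limit of a geodesic to the outgoing one. For simple $g$, the **renormalized boundary distance** $d^R_g(p,q)$ is the renormalized length of the geodesic from $p$ to $q$.

For any AH metric, two nearby boundary points are joined by exactly one geodesic that stays close to them (§2.1). We call it **short**. Its renormalized length defines $d_g^R$ near the diagonal of $\partial M\times\partial M$.

A **pair** consists of $A\in C^\infty(M;T^*M\otimes\mathbb C^{d\times d})$ and $\Phi\in\rho C^\infty(M;\mathbb C^{d\times d})$. Along a unit speed geodesic with two endpoints, solve
$$\dot P+(A(\dot\gamma)+\Phi)P=0,\qquad P(-\infty)=\mathrm{id}.\tag{1.2}$$
The matrices $P(+\infty)$ form the **non-Abelian X-ray transform** of the pair. They are unchanged by the **gauge transformations**
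$$(A,\Phi)\mapsto(Q^{-1}dQ+Q^{-1}AQ,\;Q^{-1}\Phi Q),$$
where $Q$ is smooth, invertible and equal to the identity on $\partial M$.

### 1.3 Main Results

Our first theorem is local at infinity. It assumes nothing about curvature, conjugate points or trapping.

**Theorem 1.** *Let $n\ge2$, let $g,g'$ be AH metrics on $M^\circ$, and let $\Sigma\subset\partial M$ be open. Suppose that $d^R_g=d^R_{g'}$ near the diagonal of $\Sigma\times\Sigma$. Then the normal forms (1.1) of $g$ and $g'$ agree in a neighborhood of $\{0\}\times\Sigma$. In particular, $g$ and $g'$ are isometric near $\Sigma$ by a map fixing $\Sigma$.*

The global problem therefore reduces to a compact one.

**Theorem 2.** *Let $n\geq2$. Suppose that $g,g'$ are nontrapping AH metrics with $S_g=S_{g'}$, or simple AH metrics with $d_g^R=d_{g'}^R$.*

*(i) After pulling back $g'$ by a diffeomorphism of $M$ fixing $\partial M$, there is $a>0$ such that $g=g'$ on $\{\rho<2a\}$ and the two metrics have the same lens data on $M_a$.*

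*(ii) If $(M^\circ,g)$ carries a strictly convex function, then $g=\Psi^*g'$ for a diffeomorphism $\Psi$ of $M$ fixing $\partial M$.*

The hypothesis in (ii) concerns $g$ alone and allows conjugate points. It holds if $M$ is simply connected and $g$ has nonpositive curvature, or more generally no focal points, since the squared distance from a point is then strictly convex.

We do not prove rigidity for all simple AH metrics. By (i), this would follow from Michel's conjecture [M] for compact simple manifolds. Compact simple manifolds need not admit strictly convex functions [A, La].

Once the metric is known, we can recover the pair.

**Theorem 3.** *Let $n\ge2$, let $g$ be AH, and let $(A,\Phi)$ and $(\tilde A,\tilde\Phi)$ be pairs.*

*(i) If their transforms agree on the short geodesics with endpoints in an open set $\Sigma\subset\partial M$, then the pairs are gauge equivalent in a neighborhood of $\Sigma$.*

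*(ii) Suppose that their transforms agree on every geodesic with two endpoints. Then the pairs are gauge equivalent on $M$ if $(M^\circ,g)$ carries a strictly convex function. The same holds, with no restriction on topology or trapping, if $g$ has negative curvature and both pairs are skew-Hermitian.*

All three theorems follow from one statement about linear transforms. We call a field $f$ on the collar **tangential** if it has one of the following two forms, with coefficients $f_{ij},f_i,f_0$ smooth up to $\rho=0$.

- **(M)** $f=\rho^{-1}f_{ij}\,dy^idy^j$ is a symmetric 2-tensor. We set $f(\gamma,\dot\gamma)=f_\gamma(\dot\gamma,\dot\gamma)$ and $W=1$.
- **(C)** $f=f_i\,dy^i+\rho f_0$ is the sum of a $\mathbb C^d$-valued 1-form and a function, and $f(\gamma,\dot\gamma)=f_i\dot y^i+\rho f_0$. A pair with $A(\partial_\rho)=0$ is given, and $W$ solves $\dot W=W(A(\dot\gamma)+\Phi)$, $W(0)=\mathrm{id}$.

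In both cases we put
$$If(\gamma)=\int_{\mathbb R}W(t)f(\gamma(t),\dot\gamma(t))\,dt.\tag{1.3}$$

**Theorem 4.** *Let $n\geq2$, let $g$ be AH, let $p_0\in\partial M$, and let $f$ be tangential. Suppose that for some $C$, all short geodesics with endpoints near $p_0$ satisfy*
$$|If(\gamma)|\le C\int_\gamma\big(|f|_g^2+|\nabla f|_g^2\big)dt+C\Big(\int_\gamma|f|_g\,dt\Big)^2.\tag{1.4}$$
*Then $f=0$ in a neighborhood of $p_0$ in $M$.*

The proof is by contradiction. A field satisfying (1.4) vanishes to infinite order at $\partial M$. If it does not vanish near $p_0$, we magnify it around the maxima of a sequence of exponential weights. The sequence can be chosen so that $f$ is exponentially small compared with the scale of magnification, which makes the right side of (1.4) negligible despite any loss of derivatives. An elliptic estimate then produces a nonzero limit whose integrals over a family of parabolas vanish. A Fourier transform excludes this. The hypothesis $n\ge2$ is used only for ellipticity.

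### 1.4 Motivation and Historical Discussion

Recovering a bulk metric from renormalized geodesic lengths is a basic question in the AdS/CFT correspondence; see Porrati and Rabadán [PR]. Graham, Guillarmou, Stefanov and Uhlmann [GGSU] formulated it for AH manifolds. They recovered the Taylor series of the metric at infinity, and proved rigidity for a class of analytic metrics and deformation rigidity in nonpositive curvature. Lefeuvre [Le] treated negatively curved surfaces. Humbert and Muñoz-Thon [HM] treat metrics in a fixed conformal class. Theorems 1 and 2 require no analyticity, closeness or conformal relation between the metrics.

The linear local problem at infinity was solved for functions by Eptaminitakis and Graham [EGra], for metrics that are even modulo $O(\rho^5)$. For smooth integrands, Theorem 4 removes the evenness assumption and extends the result to 2-tensors and matrix attenuations.

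The non-Abelian transform on AH manifolds was studied by Grebnev [Gr] under assumptions on curvature and decay, and on simple surfaces in [EGre]. Our boundary determination follows the short geodesic arguments of [GGSU] and [EGre].

On compact manifolds, the local method for X-ray transforms is due to Uhlmann and Vasy [UV]. Stefanov, Uhlmann and Vasy extended it to tensors [SUV1] and to lens rigidity [SUV2]. The case of connections is in [PSUZ]. We use the global theorems of [SUV2], [PSUZ] and [GPSU] on $M_a$.

Several further ideas are borrowed:

- The backprojection over nearly tangent geodesics, and its ellipticity modulo potentials, come from [UV, SUV1].
- The parabolic scaling is that of Vasy's semiclassical treatment [V].
- The control of quadratic remainders by interpolation is familiar from local rigidity [CDS, SU].
- Combining a blow-up with a Liouville theorem is a standard device in elliptic theory; see [Si].

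The new step is the choice of scales in §4, which allows these tools to reach infinity and to handle the nonlinear problem directly.

### 1.5 Outline

In §2 we localize near a boundary point and introduce parabolic charts. In §3 we prove Theorems 1, 2 and 3 assuming Theorem 4, which is proved in §4. Appendix A states the compact rigidity theorems and the pseudodifferential lemma that we quote.

## 2. Geometry Near a Point at Infinity

### 2.1 Localization

Fix $p_0\in\partial M$, and coordinates $y$ centered at $p_0$ in which $h_0(p_0)$ is the identity matrix. Let $\beta\in C_c^\infty(\mathbb R^{n+1};[0,1])$ equal $1$ on the ball of radius $10$. For small $\delta>0$, define on the half-space $\{\rho>0\}$
$$g^\delta=\frac{d\rho^2+k}{\rho^2},\qquad k(\rho,y)=\mathrm{id}+\beta(\rho,y)\big(h_{\delta\rho}(\delta y)-\mathrm{id}\big).\tag{2.1}$$
On the half-ball of radius $10$, this is the pullback of $g$ by the dilation by $\delta$. It differs from the hyperbolic metric by $O(\delta)$, together with each covariant derivative.

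**Lemma 2.1.** *For small $\delta$, the metric $g^\delta$ has the following properties.*

*(a) It is a simple AH metric with sectional curvature at most $-1/2$. Its curvature tensor is bounded with all covariant derivatives.*

*(b) A unit speed geodesic with $\dot\rho(0)=0$ satisfies $\rho(t)\le\rho(0)/\cosh(t/\sqrt2)$.*

*(c) A geodesic with endpoints in $\{|y|\le2\}$ stays in the half-ball of radius $4$.*

*(d) For distinct $p,q\in\mathbb R^n$,*
$$d^R_{g^\delta}(p,q)=\lim_{a\to0}\Big(d_{g^\delta}\big((a,p),(a,q)\big)+2\log a\Big)=2\log|p-q|+O(\delta).$$

*Proof.* The curvature bounds follow from the closeness to the hyperbolic metric. The metric is hyperbolic near the point at infinity of the half-space, so it is AH on a ball. It is a Cartan–Hadamard metric, hence simple.

The functions $u_1=1/\rho$ and $u_2=(\rho^2+|y|^2-9)/\rho$ satisfy $\nabla^2u_i=u_ig$ in the hyperbolic metric, with $|du_1|=u_1$ and $|du_2|\le|u_2|+6$. For $g^\delta$ we therefore have $\nabla^2u_1\ge\frac12u_1g^\delta$, which gives (b). We also have $\nabla^2u_2>0$ wherever $u_2\ge1$. On a geodesic as in (c), $u_2\to-\infty$ at both ends. Hence $u_2<1$ along it, which proves (c).

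The points of height $a$ on the geodesic from $p$ to $q$ are at distance $O(a)$ from $(a,p)$ and $(a,q)$. This gives the first equality in (d). For the second, compare $g^\delta$ with the two hyperbolic metrics $\rho^{-2}(d\rho^2+(1\pm C\delta)|dy|^2)$. ∎

Parts (a) and (c) give the existence and uniqueness of short geodesics. The dilation shifts $d^R$ by $2\log\delta$. Thus (d) shows that for a smooth curve $c$ in $\partial M$ with $c(0)=p_0$ and $\dot c(0)\neq0$,
$$|\dot c(0)|_{h_0}=\lim_{t\to0^+}t^{-1}\exp\big(\tfrac12d^R_g(p_0,c(t))\big).\tag{2.2}$$

When working near $p_0$, we fix a small $\delta$, write $g$ for $g^\delta$, and pull back all fields by the dilation. A pair is then $O(\rho)$ in the $g$-norm, with all covariant derivatives. By (b), the matrices $P$, $W$ and their inverses are uniformly bounded on short geodesics. In particular, the origin of time in (1.3) only affects the constant in (1.4).

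### 2.2 A Convex Function

On $\{|y|<1\}$ set
$$\theta(y)=1-|y|^2,\qquad\psi=\log(\theta/\rho).$$
Each region $\{\psi\geq R\}$ has compact closure in the closed half-space and contains a neighborhood of the origin, apart from the boundary $\rho=0$. On it, $\rho\le e^{-\psi}$, and $|d\psi|_g\le C$ if $R\geq0$.

**Lemma 2.2.** *There are $R,C_0>0$ with the following property. Let $0<\varepsilon\le1/10$, and let $\gamma$ be a unit speed geodesic with $\psi(\gamma(0))\ge R+1$ and $|\frac{d}{dt}\psi(\gamma(t))|\le2\varepsilon$ at $t=0$. Then $\gamma$ stays in $\{\psi>R\}$, and*
$$\psi(\gamma(t))-\psi(\gamma(0))\ \ge\ \max\Big\{\varepsilon^2\Big(\frac{|t|}{2\varepsilon}-C_0\Big),\ \frac{|t|}2-C_0\Big\}.$$

*Proof.* Write $e^\psi=u_3+\rho$, where $u_3=(1-|y|^2-\rho^2)/\rho$. In the hyperbolic metric, $\nabla^2u_3=u_3g$ and $|du_3|\le|u_3|+2$. Hence, for small $\delta$ and large $R$, we have $\nabla^2e^\psi\ge\frac12e^\psi g$ on $\{\psi\ge R\}$.

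Define $t_0\le3\varepsilon$ by $\tanh t_0=2\sqrt2\,\varepsilon$. Comparison with $\ddot u=u/2$ gives
$$\psi(\gamma(t))-\psi(\gamma(0))\ge\log\cosh\big(|t|/\sqrt2-t_0\big)-\log\cosh t_0$$
as long as $\gamma$ remains in $\{\psi\geq R\}$. The right side exceeds $-1$, so this holds for all $t$. Now use $\log\cosh x\ge|x|-1$ and $\log\cosh(\varepsilon x)\ge\varepsilon^2\log\cosh x$. ∎

Such a geodesic has its endpoints in $\{|y|\le1\}$, so it is short.

### 2.3 Parabolic Charts

For $x=(\rho_x,y_x)$ with $\psi(x)\geq R$ and $0<\varepsilon\le1$, define a chart $\kappa=\kappa_{x,\varepsilon}$, with coordinates $z=(X,Y)\in\mathbb R\times\mathbb R^n$, by
$$\psi=\psi(x)+\varepsilon^2X,\qquad y=y_x+\varepsilon\rho_x\,k(0,y_x)^{-1/2}Y.\tag{2.3}$$
The transition maps between these charts are affine. We write $B_r=\{|z|<r\}$.

In the chart we use the metric $g_\varepsilon=\varepsilon^{-2}\kappa^*g$ and its arclength $s=t/\varepsilon$. Primes denote derivatives in $s$. In case (C) we use the pair $(\kappa^*A,\varepsilon\kappa^*\Phi)$.

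**Lemma 2.3.** *For large $\psi(x)$, the Christoffel symbols of $g_\varepsilon$ are bounded in $C^\infty$ on compact sets, uniformly in $x$ and $\varepsilon$. As $\varepsilon\to0$ and $\psi(x)\to\infty$, the following hold in $C^\infty$ on compact sets: $g_\varepsilon\to|dY|^2$, the rescaled pair tends to zero, and the geodesic equation tends to*
$$X''=|Y'|^2,\qquad Y''=0.\tag{2.4}$$
*Moreover $\Gamma^c_{XX}=0$. On each half-cylinder $\{X\ge-\Lambda,\ |Y|\le\Lambda\}$, the symbols $\Gamma^c_{Xi}$ are $O(\varepsilon)$ with all derivatives.*

*Proof.* We have
$$\rho\circ\kappa=\rho_xe^{-\varepsilon^2X}\theta(y)/\theta(y_x),\qquad\rho_x/\theta(y_x)=e^{-\psi(x)}.$$
For $\varepsilon=1$ this gives $\kappa^*g=dX^2+e^{2X}|dY|^2+O(e^{-\psi(x)})$ in $C^\infty$ on compact sets. Passing to general $\varepsilon$ multiplies $\Gamma^c_{ab}$ by $\varepsilon^{\deg a+\deg b-\deg c}$, where $\deg X=2$ and $\deg Y^i=1$. The exponent is zero for $\Gamma^X_{ij}$ and positive otherwise. This proves the assertions about compact sets.

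The curves $Y=\text{const}$ are vertical geodesics on which $X$ is an affine parameter, so $\Gamma_{XX}^c=0$. In the coordinates $r=-\log\rho$ and $y$, we have $\nabla_{\partial_r}\partial_{y^i}=H_i^j\partial_{y^j}$, with $H=\mathrm{id}-\frac12\rho k^{-1}\partial_\rho k$. Up to the constant linear map in (2.3), it follows that
$$\Gamma^j_{Xi}=\varepsilon^2H_i^j,\qquad\Gamma^X_{Xi}=\varepsilon\rho_xH_i^j\,\partial_{y^j}\log\theta.$$
These satisfy the stated bounds on the entire half-cylinder. ∎

We shall also apply $I$ to 2-tensors, or to sums of a 1-form and a function, that are not tangential. In case (M), let $D$ be the symmetrized covariant derivative on 1-forms $w$. In case (C), let $Dw=(dw+Aw)+\Phi w$ for $\mathbb C^d$-valued functions $w$. In both cases the integrand of $I(Dw)$ is a derivative along the geodesic. Hence $I(Dw)=0$ if $w$ has compact support.

In the chart we represent $f$ by a field $F$ as follows.

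- In case (M), both $f$ and $w$ are pulled back by $\varepsilon^{-2}\kappa^*$.
- In case (C), the 1-form part of $f$ and the function $w$ are pulled back by $\varepsilon^{-1}\kappa^*$. The function part of $f$ is pulled back by $\kappa^*$.

Then $F(\gamma,\gamma')=f(\gamma,\dot\gamma)$, and $D$ becomes the operator $D$ of the rescaled metric and pair. We write $IF=\varepsilon^{-1}If$ for the integral with respect to $s$.

If $f$ is tangential, then $F$ has no $X$-components. On compact sets, its Euclidean norm is then $(1+o(1))|f|_g$ in the limit of Lemma 2.3. In that limit, $D$ tends to $d$ in case (C). In case (M) it tends to the operator given by
$$(Dw)_{XX}=\partial_Xw_X,\quad 2(Dw)_{Xi}=\partial_Xw_i+\partial_iw_X,\quad 2(Dw)_{ij}=\partial_iw_j+\partial_jw_i+2\delta_{ij}w_X.\tag{2.5}$$

Finally, Lemma 2.2 says that a unit speed geodesic with $|X'(0)|\le2$ satisfies
$$X(\gamma(s))\ge X(\gamma(0))+|s|/2-C_0\qquad(s\in\mathbb R).\tag{2.6}$$
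Here $X=(\psi-\psi(x))/\varepsilon^2$ is regarded as a function on all of $\{\psi\geq R\}$.

## 3. The Nonlinear Problems

This section derives Theorems 1, 2 and 3 from Theorem 4.

### 3.1 Local Rigidity – Proof of Theorem 1

The remainder in the linearization of $d^R$ can be estimated on the unperturbed geodesic alone.

**Lemma 3.1.** *Let $g,g'$ be two metrics of the form (2.1), with $\delta$ small and $k=k'$ at $\rho=0$. Put $f=g'-g$. If $\gamma$ is a $g$-geodesic with endpoints $p,q\in\{|y|\le2\}$, then*
$$\big|d^R_{g'}(p,q)-d_g^R(p,q)-\tfrac12If(\gamma)\big|\le C\int_\gamma\big(|f|_g^2+|\nabla f|_g^2\big)dt.$$

*Proof.* Let $x_\pm$ be the two points of $\gamma$ at a small height $a$. Parametrize the segment between them by $g'$-arclength, as $\sigma:[0,\ell]\to\{\rho>0\}$. Since $\gamma$ is a $g$-geodesic, the geodesic curvature $\nu$ of $\sigma$ for $g'$ satisfies $\nu\le C|\nabla f|_g=O(\delta)$.

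Let $b=d_{g'}(x_-,\cdot)$ and $\phi=(b\circ\sigma)'$, so that $\phi(0)=1$. Hessian comparison gives $\nabla'^2b\ge c\,(g'-db^2)$, with $c=1/\sqrt2$. The acceleration of $\sigma$ is orthogonal to its velocity, so
$$\phi'\ge c(1-\phi^2)-\nu\sqrt{1-\phi^2}\ge\frac c2(1-\phi^2)-\frac{\nu^2}{2c}.$$
As $\nu<c$, the function $\phi$ cannot reach zero. In particular $\sigma$ does not return to $x_-$. Integrating and using $\phi(\ell)\le1$, we obtain
$$0\le\ell-d_{g'}(x_-,x_+)=\int_0^\ell(1-\phi)\le\int_0^\ell(1-\phi^2)\le c^{-2}\int_0^\ell\nu^2.$$

On the other hand, integrating over the same segment,
$$\ell-d_g(x_-,x_+)=\int\Big(\sqrt{1+f(\dot\gamma,\dot\gamma)}-1\Big)dt=\frac12\int f(\dot\gamma,\dot\gamma)\,dt+O\Big(\int|f|_g^2\,dt\Big).$$
The points $x_\pm$ are at distance $O(a)$ from $(a,p)$ and $(a,q)$. By Lemma 2.1(d), the difference $d_{g'}(x_-,x_+)-d_g(x_-,x_+)$ tends to $d^R_{g'}(p,q)-d^R_g(p,q)$ as $a\to0$. The claim follows. ∎

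*Proof of Theorem 1.* By (2.2), $h_0=h_0'$ on $\Sigma$. Identify the two collars by means of (1.1). Given $p_0\in\Sigma$, localize both metrics with the same coordinates and the same small $\delta$.

The difference $f=g'-g$ is tangential of type (M). By Lemma 2.1(c), the renormalized distances of the localized metrics agree on $\{|y|\le2\}$. Lemma 3.1 therefore gives (1.4), and Theorem 4 shows that $f=0$ near $p_0$. ∎

### 3.2 Global Rigidity – Proof of Theorem 2

We first arrange that $S_g=S_{g'}$ and $L_g=L_{g'}$, where the lengths are regarded as functions of the incoming limit. For simple metrics with the same $d^R$, this is proved in [GGSU, Section 5].

Suppose instead that only $S_g=S_{g'}$ is known. Apply the first variation formula to the segments $\gamma\cap M_a$ and let $a\to0$. The rescaled flow is smooth and transversal to the boundary, so the result is
$$dL_g=S_g^*\alpha-\alpha,$$
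where $\alpha=\eta\cdot dy$. Hence $L_g-L_{g'}$ is a constant $c$. Replacing $h_0'$ by $e^ch_0'$ leaves $S_{g'}$ unchanged and adds $c$ to $L_{g'}$.

Next we check the hypothesis of Theorem 1. On a short geodesic, $\rho|\eta|_{h_\rho}=1$ at the highest point, and $\frac d{dt}\log|\eta|_{h_\rho}=O(\rho)$. By Lemma 2.1, its incoming covector therefore tends to infinity as its endpoints approach a common point. Conversely, geodesics with large incoming covector are short [GGSU, Lemma 2.8].

Thus, for $p$ close to $q$, consider the $g'$-geodesic with the same incoming limit as the short $g$-geodesic from $p$ to $q$. It is short, and it has the same endpoints and renormalized length. So $d_g^R=d_{g'}^R$ near the diagonal.

By Theorem 1 and compactness, the two normal forms agree on a collar. The identification of the two collars, restricted to a smaller one, extends to a diffeomorphism of $M$. We may therefore assume that $g=g'$ on $\{\rho<2a\}$. Take $a$ small enough that $1/\rho$ is strictly convex there. Then $\partial M_a$ is strictly convex, and a geodesic that leaves $M_a$ never returns.

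A vector entering $M_a$ has the same backward trajectory for both metrics, and hence the same incoming limit. The outgoing limits therefore agree. Following the common flow in the collar backward from the outgoing limit, we find the same exit vector from $M_a$. The renormalized lengths agree, as do the two exterior parts, so the lengths in $M_a$ agree too. This proves (i).

Under the hypothesis of (ii), Theorem A.1 gives an isometry between $(M_a,g)$ and $(M_a,g')$ that fixes $\partial M_a$. It preserves normal geodesics, and $g=g'$ near $\partial M_a$, so it is the identity near $\partial M_a$. Extending it by the identity proves (ii). ∎

### 3.3 Proof of Gauge Equivalence

We prove Theorem 3. Solve $\partial_\rho Q+A(\partial_\rho)Q=0$ in the collar, with $Q=\mathrm{id}$ at $\rho=0$. Extend $Q$ to $M$ as $Q(\chi(\rho)\rho,y)$, where $\chi$ is a cutoff equal to $1$ near $0$. This gauge transformation is unitary if $A$ is skew-Hermitian. Applying the construction to both pairs, we may assume that $A(\partial_\rho)=\tilde A(\partial_\rho)=0$ near $\partial M$.

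Then $f=(\tilde A-A)+(\tilde\Phi-\Phi)$ is tangential of type (C), with values in $\mathbb C^{d\times d}$. The solutions $P,\tilde P$ of (1.2) satisfy the pseudolinearization identity
$$\frac d{dt}\big(P^{-1}\tilde P\big)=-P^{-1}f\tilde P.$$
On short geodesics this gives $|\tilde P-P|\le C\int|f|_g\,dt$. If $P(+\infty)=\tilde P(+\infty)$, it also gives $\int P^{-1}f\tilde P\,dt=0$. Consequently,
$$\Big|\int P^{-1}fP\,dt\Big|\le C\Big(\int|f|_g\,dt\Big)^2.$$
Up to conjugation by $P(0)$, the integral on the left is $If$ for the pair $(\operatorname{ad}A,\operatorname{ad}\Phi)$. Theorem 4 proves (i).

For (ii), part (i) allows us to assume that the pairs coincide on $\{\rho<2a\}$, where $1/\rho$ is strictly convex. Cancelling the common transport in the collar, we see that their transports along nontrapped geodesics of $M_a$ agree.

Theorem A.2 gives a gauge equivalence $Q$ on $M_a$ with $Q=\mathrm{id}$ on $\partial M_a$. Near $\partial M_a$ it satisfies $\partial_\rho Q=0$, so it extends smoothly by the identity. ∎

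## 4. Unique Continuation from Infinity

We localize as in §2.1, so that (1.4) holds for all geodesics with endpoints in $\{|y|\le2\}$. Theorem 4 follows from the next two results, which are proved in §4.1 and §4.3.

**Lemma 4.1.** *The field $f$ vanishes to infinite order on $\{\rho=0,\ |y|<2\}$.*

**Proposition 4.2.** *Suppose that $\varepsilon_j\to0$, that $\psi(x_j)\to\infty$, and that*
$$0<m_j\le e^{-1/\varepsilon_j},\qquad|f|_g\le m_j\exp\big(-(\psi-\psi(x_j))/\varepsilon_j^2\big)\quad\text{on }\{\psi\ge R\}.\tag{4.1}$$
*Let $F_j$ represent $f$ in the chart $\kappa_{x_j,\varepsilon_j}$. Then for every $\Lambda>0$:*

*(a) $m_j^{-1}IF_j(\gamma)\to0$, uniformly over unit speed geodesics with $\gamma(0)\in B_\Lambda$ and $|X'(0)|\le2$;*

*(b) the sequence $m_j^{-1}F_j$ is bounded in $C^1(B_\Lambda)$ for large $j$.*

*Proof of Theorem 4.* It suffices to show that $f$ vanishes on $\{\psi>b\}$ for some $b$. Suppose that it does not.

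*Choice of scales.* By Lemma 4.1, for each $\tau>0$ the function $e^{\tau\psi}|f|_g$ attains its maximum over $\{\psi\ge R\}$ at some point $x_\tau$. Put $m_\tau=|f(x_\tau)|_g>0$. Since $f$ is bounded and is nonzero at points with arbitrarily large $\psi$, we have $\psi(x_\tau)\to\infty$ as $\tau\to\infty$.

We claim that $m_\tau\le e^{-\sqrt\tau}$ for infinitely many $\tau=2^j$. Otherwise, the maximality of $x_\tau$ gives, for all large such $\tau$,
$$\psi(x_{2\tau})-\psi(x_\tau)\le\frac1\tau\log\frac{m_\tau}{m_{2\tau}}\le\frac{C+\sqrt{2\tau}}\tau.$$
The right side is summable in $j$. This contradicts $\psi(x_\tau)\to\infty$.

Setting $\varepsilon=\tau^{-1/2}$ along the resulting subsequence, we obtain (4.1), with equality in the second inequality at $x_j$.

*Passage to the limit.* By Proposition 4.2(b), a subsequence of $m_j^{-1}F_j$ converges locally uniformly on $\mathbb R^{n+1}$ to a continuous field $F$. It has no $X$-components, and
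$$|F(0)|=1,\qquad|F|\le e^{-X}.$$
For $\omega\in\mathbb S^{n-1}$, let $F_\omega$ be the function obtained by evaluating $F$ on the vector $(0,\omega)$.

Consider the unit speed geodesics issuing from $(X,Y)$ in the direction $(0,\omega)$. By Lemma 2.3, they converge in $C^1_{\rm loc}$ to the parabola $s\mapsto(X+s^2/2,Y+s\omega)$, and the weights $W$ tend to the identity. By (4.1) and (2.6), the integrands of $m_j^{-1}IF_j$ are bounded by $Ce^{-|s|/2}$. Proposition 4.2(a) and dominated convergence give
$$\int_{\mathbb R}F_\omega(X+s^2/2,\,Y+s\omega)\,ds=0\qquad\text{for all }(X,Y).$$

*The Liouville argument.* The last equation says that the bounded function $e^XF_\omega$ is annihilated by convolution with a finite measure. The Fourier transform of that measure is
$$\int_{\mathbb R}e^{-s^2/2+i\sigma s^2/2+is\,\eta\cdot\omega}\,ds=\Big(\frac{2\pi}{1-i\sigma}\Big)^{1/2}\exp\Big(-\frac{(\eta\cdot\omega)^2}{2(1-i\sigma)}\Big).$$
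This is smooth and nowhere zero. Every Schwartz function with compactly supported Fourier transform is therefore the convolution of this measure with another Schwartz function. It follows that $F_\omega=0$.

Since $\omega$ was arbitrary and $F$ has no $X$-components, we get $F=0$. In case (C), the 1-form and the function are separated by using both $\omega$ and $-\omega$. This contradicts $|F(0)|=1$. ∎

### 4.1 Boundary Determination – Proof of Lemma 4.1

Suppose that $|f|_g=O(\rho^j)$ over $\{|y|<2\}$ for some $j\geq1$, as is the case for $j=1$. Since the coefficients of $f$ are smooth, $|\nabla f|_g=O(\rho^j)$ as well. Write the leading term of $f$ as $\rho^{j-2}b(y)$ in case (M), where $b$ is a 2-tensor. In case (C), write it as $\rho^{j-1}b(y)+\rho^jb_0(y)$, where $b$ is a 1-form.

Fix $|y_0|<2$ and a vector $\omega$ of unit length for $k(0,y_0)$. Let $\gamma_a$ be the geodesic through $(a,y_0)$ in the horizontal direction $\omega$. By Lemma 2.1(b), it stays within Euclidean distance $O(a)$ of $(0,y_0)$, and the right side of (1.4) is $O(a^{2j})$.

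After translation by $-y_0$ and dilation by $1/a$, the geodesic converges to $(\operatorname{sech}t,\ \omega\tanh t)$ as $a\to0$, and $W\to\mathrm{id}$. Dividing (1.4) by $a^j$ and using dominated convergence gives
$$b(\omega,\omega)\int_{\mathbb R}\operatorname{sech}^{j+2}t\,dt=0$$
in case (M), and
$$b(\omega)\int_{\mathbb R}\operatorname{sech}^{j+1}t\,dt+b_0\int_{\mathbb R}\operatorname{sech}^jt\,dt=0$$
in case (C). As $\omega$ is arbitrary, the leading term vanishes. Induction on $j$ completes the proof. ∎

### 4.2 Regularity Modulo Potentials

Work in a chart $\kappa_{x,\varepsilon}$. For $z\in B_5$, $|\lambda|\le1$ and $\omega\in\mathbb S^{n-1}$, let $v$ be the positive multiple of $(\lambda,\omega)$ of unit $g_\varepsilon$-length. Let $\gamma_{z,v}$ be the corresponding geodesic. Let $e_v$ be the map that evaluates a field on $v$, and $e_v^*$ its Euclidean adjoint.

Choose an even function $\chi\in C_c^\infty((-1,1))$ with $\chi\geq0$ and $\chi(0)>0$. Define
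$$NF(z)=\int_{\mathbb S^{n-1}}\int_{\mathbb R}\chi(\lambda)\,e_v^*\,IF(\gamma_{z,v})\,d\lambda\,d\omega.\tag{4.2}$$
The integral $IF$ is taken over the entire geodesic, including its part outside the chart.

**Lemma 4.3.** *For every integer $l\geq1$ there is $C$ such that the following holds when $\varepsilon$ is small and $\psi(x)$ is large. Suppose that $f$ is tangential and $|f|_g\le\mu e^{-X}$ on $\{\psi\geq R\}$. Then there is a smooth $w$ on $B_5$ such that*
$$\|w\|_{H^1(B_5)}\le C\mu,\qquad\|F-Dw\|_{H^l(B_3)}\le C\big(\mu+\|NF\|_{H^{l+1}(B_4)}\big).$$

*Proof.* All constants below are independent of $x$ and $\varepsilon$.

*Step 1: fields supported in $\overline{B_5}$.* By (2.6), only a fixed bounded range of $s$ contributes to $N$ on such fields. For the limiting equation (2.4),
$$\gamma_{z,v}(s)-z=s\,(\lambda+s/2,\ \omega).$$
Write this vector as $r\vartheta$, where $\vartheta\in\mathbb S^n$ is the direction of $(\lambda+s/2,\omega)$. The map $(s,\lambda,\omega)\mapsto(r,\vartheta)$ is a diffeomorphism onto its image, also across $s=0$.

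By Lemma 2.3, this persists on compact sets for the actual geodesics, with uniform bounds on all derivatives. Lemma A.3 shows that $N$ is a classical pseudodifferential operator of order $-1$ with uniform symbol bounds. Its principal symbol tends to the symbol $\sigma_0$ given by
$$\langle\sigma_0(\zeta)F,F\rangle=2\pi\iint\chi(\lambda)\,|e_vF|^2\,\delta_0(\zeta\cdot v)\,d\lambda\,d\omega,\qquad v=(\lambda,\omega),$$
where $\delta_0$ is the Dirac mass.

Let $\zeta\ne0$. Since $n\geq2$, the hyperplane $\zeta^\perp$ contains a vector $(0,\omega)$. Thus the vectors $v\in\zeta^\perp$ with $\chi(\lambda)>0$ generate a nonempty open cone in $\zeta^\perp$, symmetric about the origin.

Suppose that $\sigma_0(\zeta)F=0$. Then $e_vF=0$ for all these $v$. In case (M), it follows that $F$ vanishes on $\zeta^\perp$, so $F$ is the symmetric product of $\zeta$ with a covector. In case (C), the function part vanishes and the 1-form part is a multiple of $\zeta$. In both cases $F$ lies in the range of the principal symbol of $D$.

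Hence the system $(N,D^*)$ is uniformly overdetermined elliptic, where $D^*$ is the Euclidean formal adjoint. For $\tilde F\in L^2$ supported in $\overline{B_5}$, interior elliptic regularity gives
$$\|\tilde F\|_{H^l(B_3)}\le C\big(\|N\tilde F\|_{H^{l+1}(B_4)}+\|D^*\tilde F\|_{H^{l-1}(B_4)}+\|\tilde F\|_{L^2}\big).\tag{4.3}$$

*Step 2: the exterior part.* Let $F^\circ$ represent the field that equals $f$ outside $\kappa(B_5)$ and zero inside. We claim that
$$\|NF^\circ\|_{C^{l+1}(B_4)}\le C\mu.\tag{4.4}$$
A geodesic starting in $B_4$ needs a time $|s|\geq s_0>0$ to leave $B_5$. Use a smooth dyadic partition in $|s|$ to write $NF^\circ=\sum_TN_TF^\circ$, where $T=1,2,4,\dots$. The term $T=1$ is supported in $s_0/2\le|s|\le2$, and the others in $T/2\le|s|\le2T$. On the corresponding parts of the geodesics, (2.6) gives $|f|_g\le C\mu e^{-T/4}$.

Suppose first that $\varepsilon T\le\varepsilon_1$, where $\varepsilon_1$ is a small fixed number. Pass to the chart $\kappa_{x,\varepsilon T}$. There the initial point is $(X/T^2,Y/T)$, the initial direction is $(\lambda/T,\omega)$, and the time is $s/T$. These range over a fixed compact set, with $|s/T|$ bounded below.

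Treat the two signs of $s$ separately. As in Step 1, the map from $(s/T,\lambda/T,\omega)$ to the endpoint is a diffeomorphism, with uniform bounds on the derivatives of its inverse, including derivatives in the initial point. Taking the endpoint as the variable of integration, we obtain a smooth kernel. The change of variables and the factors depending on $\lambda=T(\lambda/T)$ cost only powers of $T$. Thus
$$\|N_TF^\circ\|_{C^{l+1}(B_4)}\le CT^C\mu e^{-T/4}.$$

If $\varepsilon T>\varepsilon_1$, use the metric $g$ and the time $t=\varepsilon s$, so that $\varepsilon_1/2\le|t|\le2\varepsilon T$. Each derivative of the geodesic flow and of $W$ is bounded by $Ce^{C|t|}$. In nonpositive curvature, the exponential map is a diffeomorphism whose differential does not decrease norms. Its inverse therefore satisfies bounds of the same form, jointly in both points.

We again integrate over the endpoint, which ranges over a set of volume at most $Ce^{C\varepsilon T}$. The rescaling and the cutoffs cost powers of $\varepsilon^{-1}\le T/\varepsilon_1$. Thus
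$$\|N_TF^\circ\|_{C^{l+1}(B_4)}\le CT^Ce^{C\varepsilon T}\mu e^{-T/4}.$$
For small $\varepsilon$, these bounds are summable over $T$. This proves (4.4).

*Step 3: a local gauge.* We have $\|w\|_{H^1}\le C\|Dw\|_{L^2}$ for $w\in H^1_0(B_5)$. For the operator (2.5), this follows by applying Poincaré's inequality to $w_X$ and then Korn's inequality. For $d$, it is Poincaré's inequality. The estimate persists under small perturbations of the coefficients.

There is therefore a solution $w\in H_0^1(B_5)$ of $D^*Dw=D^*F$. It is smooth in $B_5$ and satisfies $\|w\|_{H^1}\le C\mu$.

Let $\tilde F$ be $F-Dw$ on $B_5$, extended by zero. Then $D^*\tilde F=0$ in $B_5$ and $\|\tilde F\|_{L^2}\le C\mu$. Approximating $w$ by compactly supported fields gives $NDw=0$. Hence $N\tilde F=NF-NF^\circ$, and the lemma follows from (4.3) and (4.4). ∎

### 4.3 Compactness – Proof of Proposition 4.2

Fix $\Lambda$. We drop the index $j$, denote the central point by $x_*$, and write $X=(\psi-\psi(x_*))/\varepsilon^2$. Constants may depend on $\Lambda$ but not on $j$, which is taken large.

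For a point $x$ with $X(x)\ge-\Lambda-1$, put
$$\mu_x=me^{-X(x)}\le Ce^{-1/\varepsilon}.$$
By (4.1), the hypothesis of Lemma 4.3 holds in the chart $\kappa_{x,\varepsilon}$, with $\mu=\mu_x$.

*Step 1: the quadratic terms.* Let $\gamma$ be a unit speed geodesic starting in $\kappa_{x,\varepsilon}(B_5)$ with $|X'(0)|\le2$. By (4.1) and (2.6), we have $|f|_g\le C\mu_xe^{-|s|/2}$ on the $g$-ball of radius $\varepsilon^2$ about $\gamma(s)$. Since $\nabla^4f$ is bounded, interpolation on this ball gives
$$|\nabla f(\gamma(s))|_g\le C\varepsilon^{-2}\big(\mu_xe^{-|s|/2}\big)^{3/4}.$$
Inserting these bounds in (1.4), we find
$$|IF(\gamma)|\le C\varepsilon^{-4}\mu_x^{3/2}.\tag{4.5}$$
Since $m\le e^{-1/\varepsilon}$, this proves (a).

By Lemmas 4.1 and 2.2, each covariant derivative of $f$ decays along these geodesics faster than any exponential in $|t|$, uniformly. The derivatives of the flow and of $W$ grow at most exponentially. Consequently, for every $K$,
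$$\|NF\|_{C^K(B_5)}\le C_K\varepsilon^{-1}.$$
Fix an integer $l>3+(n+1)/2$. Interpolating the last bound, for $K=6(l+1)$, with (4.5) gives
$$\|NF\|_{C^{l+1}(B_4)}\le C\varepsilon^{-4}\mu_x^{5/4}\le\mu_x.$$
Lemma 4.3 now provides a field $w_x$ on $\kappa_{x,\varepsilon}(B_5)$ such that, in that chart,
$$\|w_x\|_{H^1(B_5)}+\|F-Dw_x\|_{H^l(B_3)}\le C\mu_x.\tag{4.6}$$

*Step 2: patching the gauges.* The metric
$$\varepsilon^{-4}d\psi^2+\varepsilon^{-2}\rho^{-2}k(0,y)$$
is uniformly close to the Euclidean metric on $B_{10}$ in each of these charts. Choose a maximal $\frac12$-separated set $\{x_i\}$ in $\{X\ge-\Lambda-1\}$ for this metric, and write $\kappa_i$ for the chart at $x_i$.

The sets $\kappa_i(B_1)$ cover the region, and the sets $\kappa_i(B_5)$ have bounded overlap. The transition maps between overlapping charts are affine and close to isometries. There is therefore a partition of unity $\{\chi_i\}$ on the region, with $\chi_i$ supported in $\kappa_i(B_2)$ and with uniformly bounded derivatives in the charts.

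On overlaps, (4.6) bounds $D(w_{x_i}-w_{x_{i'}})$ in $H^l$ by $C\mu_{x_i}$. The principal symbol of $D$ is injective. Interior regularity therefore bounds $w_{x_i}-w_{x_{i'}}$ in $H^{l+1}$ on $\kappa_i(B_2)\cap\kappa_{i'}(B_2)$ by $C\mu_{x_i}$.

Put $w=\sum_i\chi_iw_{x_i}$ and $G=f-Dw$. Since $\sum_i[D,\chi_i]=0$, on $\kappa_{i'}(B_1)\cap\{X>-\Lambda-1\}$ we have
$$G=\sum_i\chi_i(f-Dw_{x_i})-\sum_i[D,\chi_i](w_{x_i}-w_{x_{i'}}).$$
By Sobolev embedding, $G$ is bounded in $C^3$ by $Cme^{-X}$ in the local charts. The field $w$ satisfies the same bound locally in $L^2$.

Now express these estimates in the single chart $\kappa_{x_*,\varepsilon}$, on the half-cylinder $Z=\{X\ge-\Lambda,\ |Y|\le\Lambda\}$. The linear part of the transition to the chart at $x\in Z$ has norm at most $Ce^{\varepsilon^2X(x)}$ and has bounded inverse. Hence
$$\sum_{|\alpha|\le3}|\partial^\alpha G|\le Cme^{-X/2}\quad\text{on }Z,\qquad\|w\|_{L^2(Z\cap\{b<X<b+1\})}\le Cme^{-b/2}.\tag{4.7}$$

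*Step 3: integration from infinity.* The field $F=G+Dw$ has no $X$-components. In case (M), since $\Gamma^c_{XX}=0$, this says that
$$\partial_Xw_X=-G_{XX},\qquad\partial_Xw_i-2\Gamma^j_{Xi}w_j=-\partial_iw_X+2\Gamma^X_{Xi}w_X-2G_{Xi}.\tag{4.8}$$
By Lemma 2.3, the coefficients are $O(\varepsilon)$ on $Z$, with all derivatives. Nonzero solutions of the homogeneous equations thus decay no faster than $e^{-C\varepsilon X}$. In view of (4.7), first $w_X$ and then the $w_i$ must be the solutions obtained by integrating (4.8) from $X=+\infty$.

It follows that $w_X$ is bounded in $C^3$, and the $w_i$ in $C^2$, by $Cme^{-X/2}$. In case (C), the condition $A(\partial_\rho)=0$ gives the simpler equation $\partial_Xw=-G_X$, and $w$ is bounded in $C^3$ in the same way.

In both cases,
$$\|F\|_{C^1(B_\Lambda)}\le\|G\|_{C^1(B_\Lambda)}+C\|w\|_{C^2(B_\Lambda)}\le Cm.$$
This proves (b), and completes the proof of Theorem 4. ∎

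## Appendix A. Compact Rigidity Theorems and a Pseudodifferential Lemma

Let $(\Omega,g)$ be a compact, connected, oriented Riemannian manifold of dimension at least three with strictly convex boundary. Its **lens data** assign to each inward unit vector at the boundary the exit vector and the length of the corresponding geodesic.

**Theorem A.1** ([SUV2]). *Suppose that $(\Omega,g)$ has a smooth strictly convex function. Let $g'$ be a metric on $\Omega$ that agrees with $g$ at the boundary and has the same lens data. Then $g=\Psi^*g'$ for a diffeomorphism $\Psi$ fixing $\partial\Omega$.*

**Theorem A.2.** *Suppose that two smooth pairs of a connection and a Higgs field on $\Omega\times\mathbb C^d$ have the same parallel transport along every geodesic joining boundary points. Then they are related by a smooth gauge transformation equal to the identity on $\partial\Omega$, in either of the following cases:*

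- *$(\Omega,g)$ has a smooth strictly convex function* ([PSUZ, Theorem 1.1]);
- *$g$ has negative curvature and both pairs are skew-Hermitian* ([GPSU, Theorem 1.2]).

**Lemma A.3** ([FSU, Lemma 4.2]). *Let $a(z,r,\vartheta)$ be smooth in $z\in\mathbb R^{n+1}$, $r\in\mathbb R$ and $\vartheta\in\mathbb S^n$, and compactly supported in $r$. Then*
$$u\mapsto\int_{\mathbb S^n}\int_{\mathbb R}a(z,r,\vartheta)\,u(z+r\vartheta)\,dr\,d\vartheta$$
*is a classical pseudodifferential operator of order $-1$, with principal symbol*
$$2\pi\int_{\mathbb S^n}a(z,0,\vartheta)\,\delta_0(\zeta\cdot\vartheta)\,d\vartheta.$$

The full symbol is $\iint a(z,r,\vartheta)e^{ir\zeta\cdot\vartheta}\,dr\,d\vartheta$. For a fixed support in $r$, each symbol seminorm is therefore controlled by finitely many derivatives of $a$.
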